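# Height fluctuations of interacting dimers via duality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof of the Giuliani–Mastropietro–Toninelli theorem on height fluctuations of weakly interacting dimers. An algebraic identity for one renormalization step controls the marginal coupling. A duality then compares the height difference with a deterministic observable at a second value of the coupling. No continuum reference model is needed. We also obtain the moment generating function near the origin, up to a bounded factor.

## 1. Introduction

Give a perfect matching $M$ of the torus $\mathbb Z^2/L\mathbb Z^2$, $L$ even, the weight $e^{\lambda P(M)}\prod_{b\in M}\mathsf t_b$. Here $P(M)$ counts the faces bordered by two dimers. We set $\mathsf t_b=1+m(-1)^{x_1}$ for the horizontal edge with left endpoint $x$, and $\mathsf t_b=1$ for vertical edges. On local observables, let $\langle\cdot\rangle_\lambda=\lim_{m\downarrow0}\lim_{L\to\infty}\langle\cdot\rangle_{L,\lambda,m}$.

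The height difference between two faces is
$$H=h_\xi-h_\eta=\sum_b\sigma_b(1_b-\langle 1_b\rangle).$$
The sum is over the edges crossed by a dual path from $\xi$ to $\eta$, and $\sigma_b=\pm1$ according as the even endpoint of $b$ is on the right or the left.

**Theorem.** *There are $\lambda_0,t_0,C>0$ and a real-analytic function $K$ on $(-\lambda_0,\lambda_0)$, with $K(0)=1$, such that the following holds for $|\lambda|<\lambda_0$. The limit $\langle\cdot\rangle_\lambda$ exists and is translation invariant. For all $\xi\ne\eta$ and all complex $|t|\le t_0$,*
$$\Big|\log\langle e^{tH}\rangle_\lambda-\frac{K(\lambda)t^2}{2\pi^2}\log|\xi-\eta|\Big|\le C.\tag{1}$$
*Hence, by Cauchy's estimate,*
$$\langle H^2\rangle_\lambda=\frac{K(\lambda)}{\pi^2}\log|\xi-\eta|+O(1),\qquad |\langle\underbrace{H;\dots;H}_{n}\rangle_\lambda|\le C\,n!\,t_0^{-n}\quad(n\ge3).\tag{2}$$

**Previous work.** Statement (2), with larger constants $C_n$, is the main theorem of [GMT17]. The power law for the electric correlator, which (1) gives up to bounded factors, is left open in Remark 2 there. For $\lambda=0$, see [KOS] for the variance and [D] for electric correlators.

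The proof in [GMT17] builds on [F]. It combines a Gallavotti–Nicolò tree expansion, asymptotics of multi-dimer correlations, and summation along separated paths. It also imports three substantial facts about a continuum reference model (see [BM, BFM]): the beta function vanishes, the current has no anomalous dimension, and the higher current cumulants vanish. The extensions [GMT20, LL] also use the reference model, and I know of no proof that avoids it. The different method of [DKLM] concerns the integrable six-vertex model.

**What is new.** Two arguments replace the reference model, the correlation asymptotics and the path sums.

1. *A conserved quantity (§5).* Shifting either of the two Fermi points solves the linearized renormalization flow. The two solutions are asymptotically proportional, and their ratio is, to first order, a nonzero multiple of the quartic coupling. So this coupling cannot drift.
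2. *Duality (§§6, 8).* Exchanging particles and holes at one Fermi point maps the flow at $\lambda$ exponentially close to the flow at another coupling $\lambda^*$. It maps $H$ to an observable that is constant, because every vertex is covered exactly once. The two cumulant generating functions differ by a local quadratic term and a bounded remainder, which gives (1).

We still integrate scale by scale, but need only one-step norm estimates. We quote three results: Kasteleyn's formula, the tree formula for Gaussian cumulants with Gram's inequality, and the variance at $\lambda=0$ (only to get $K(0)=1$). The dimer–dimer asymptotics of [GMT17] are neither used nor reproved.

**Credit.** The fermionic representation is that of [F, GMT17]. Field renormalization follows [BGPS], and the Banach-space viewpoint is standard [GMR]. The idea that Ward identities explain marginality is in [MD, BM]; Lemma 3 is a cutoff form of Ward's differential identity. The duality is the T-duality of the physics literature [KTT]. Spreading a path into a flat connection is used at $\lambda=0$ in [D].

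Constants never depend on the scale $k$, on $\xi,\eta$, or on the small parameters $\lambda,t,m$.

## 2. Fermions

### Grassmann representation

Identify $\mathbb Z^2$ with $\mathbb Z[i]$ and put $\epsilon(x)=(-1)^{x_1+x_2}$. An edge $b$ has even endpoint $b^+$, odd endpoint $b^-$ and direction $e_b=b^--b^+$. For Grassmann variables $\psi_x$, put $E_b=e_b\psi_{b^+}\psi_{b^-}$. On the torus impose $\psi_{x+Lv}=e^{-i\epsilon(x)\theta\cdot v}\psi_x$.

Kasteleyn's formula [K, KOS] provides constants $c_\theta$ of modulus one, $\theta\in\{0,\pi\}^2$, such that $\frac12\sum_\theta c_\theta\int_\theta\prod_{b\in M}(-E_b)=1$ for every perfect matching $M$. Each of these Berezin integrals has modulus one.

Let $\alpha=e^\lambda-1$. Then $e^{\lambda P}=\prod(1+\alpha1_b1_{b'})$, over pairs of opposite sides of faces. Expand this product and group the chosen pairs into *stacks* of consecutive parallel edges, counting a single edge as a stack. Since $E_b^2=0$,
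$$\big\langle e^{\sum_b\mathsf A_b1_b}\big\rangle_{L,\lambda,m}=\sum_\theta\frac{c_\theta Z^\theta(\mathsf A)}{2Z},\qquad Z^\theta(\mathsf A)=\int_\theta e^{-\sum_bE_b+W_0},\tag{3}$$
where $Z$ is the partition function and
$$W_0=\sum_bE_b+\sum_{\text{stacks }\gamma}\alpha^{|\gamma|-1}\prod_{b\in\gamma}(-\mathsf t_be^{\mathsf A_b}E_b).$$
On the torus, closed rings multiply the coefficient of stacks of length $L$ by $1+\alpha/L$. For real $\lambda$ we have $|Z^\theta(0)|\le Z$.

Until §7 we work in the plane, with $m=0$ and complex $\lambda$.

### Slow fields

We identify a kernel $\int e^{ip\cdot(x-y)}G(p)\frac{d^2p}{(2\pi)^2}$ with its symbol $G$. For $\omega=\pm$, let
$$D_\omega(p)=i(\sin p_1+i\omega\sin p_2).$$
The free covariance is $1/(2D_+)$, with poles at $\{0,\pi\}^2$.

Fix a smooth radial function $0\le\chi\le1$, equal to $1$ on $|p|\le1$ and to $0$ on $|p|\ge2$. For a large even integer $\ell$ and $k\ge1$, put
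$$R=R_k=\ell^k,\qquad\chi_k(p)=\chi(R_kp),\qquad\mathsf C_k=\chi_k/D_\omega .$$
We regard $\mathsf C_k$ as the covariance $\langle\psi^-_\omega(x)\psi^+_\omega(y)\rangle$ of four fields $\psi^\pm_\omega$ on $\mathbb Z^2$, all other pairings being zero.

Cutting out the four poles with translates of $\chi_1$ leaves a smooth symbol $\Gamma_0$. The removed part is the covariance, under $\mathsf C_1$, of
$$\psi_x=\sum_\omega\omega^{x_2}\psi_\omega^{\epsilon(x)}(x).\tag{4}$$
This follows from $D_+(p+(0,\pi))=D_-(p)$ and $D_\omega(p+(\pi,\pi))=-D_\omega(p)$.

### Symmetries

The following maps are compatible with (4), send $E_b$ to the $E$ of the image edge, and preserve $\Gamma_0$. They also preserve every covariance of the form (radial function)$/D_\omega$, the function being real in the last row.

| | $\psi_x\mapsto$ | $\psi^\epsilon_\omega(x)\mapsto$ |
|---|---|---|
| phase | $e^{i\epsilon(x)\vartheta}\psi_x$ | $e^{i\epsilon\vartheta}\psi^\epsilon_\omega(x)$ |
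| translation | $\psi_{x+v}$ | $\omega^{v_2}\psi_\omega^{\epsilon\epsilon(v)}(x+v)$ |
| rotation | $e^{i\pi/4}\psi_{ix}$ | $e^{i\pi/4}\psi^\epsilon_\omega(ix)$, times $\epsilon$ if $\omega=-$ |
| reflection | $(-1)^{x_2}\psi_{\bar x}$ | $\psi^\epsilon_{-\omega}(\bar x)$ |
| conjugation (antilinear) | $\psi_{\bar x}$ | $\psi^\epsilon_\omega(\bar x)$ |

The covariances of the slow fields have two further symmetries, which the interaction lacks:

- the *chiral rotations* $\psi^\epsilon_\omega\mapsto e^{i\epsilon\vartheta_\omega}\psi^\epsilon_\omega$;
- the exchange $\psi^+_-\leftrightarrow\psi^-_-$, because $D_-$ is odd.

Write $\bar V$ for the average of $V$ over chiral rotations, and call $V$ *neutral* if $V=\bar V$.

### Sources

Let $y_b\in2\mathbb Z^2$ be the point with $b^+\in\{y_b,y_b+1+i\}$. For a small parameter $t$, put
$$\mathsf A_b=t\big(\bar e_bA_+(y_b)+e_bA_-(y_b)+A'_b\big).\tag{5}$$
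The sources $A_\pm(y)$, $A'_b$, and a spare copy $A''_b$, are commuting formal variables. We give $A_\pm$ *dimension* $1$ and $A',A''$ dimension $3/2$. The latter two are located at $b^+$ and will carry discretization errors.

With $J_\omega=\psi^+_\omega\psi^-_\omega$, define
$$F_1=4\sum_{y\in2\mathbb Z^2,\ \omega}A_\omega(y)J_\omega(y),\qquad F_2=\sum_\omega(\psi^+_\omega,D_\omega\psi^-_\omega),\qquad F_4=\sum_xJ_+(x)J_-(x).$$

## 3. Two norm estimates

An *interaction* is a formal sum $U=\sum_XU(X)X$ of nonconstant monomials, even in $\psi$ and invariant under $2\mathbb Z^2$. Constants are always discarded. Put
$$d(y)=\operatorname{dist}(y,\{\xi,\eta\}),\qquad w_k(y)=\frac{1+d(y)/R}{1+d(y)}.$$
Suppose $X$ has $n$ fermions, sources of dimensions $s_j$ at points $y_j$, and diameter $|X|$. Write $s=\sum s_j$. Tile $\mathbb Z^2$ by blocks $Q$ of side $R$, nested in $k$, and set
$$\|U\|_{k,\kappa,\beta}=\sup_Q\sum_{X\text{ meets }Q}|U(X)|\,(\kappa R^{-1/2})^n\,(1+|X|/R)^\beta\prod_jw_k(y_j)^{s_j}.$$
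The faces $\xi,\eta$ will enter only through the norms, never through the interactions.

### Gaussian integration

Let $\Delta_\Gamma$ be the operator that contracts one pair of fields with the covariance $\Gamma$. Thus $e^{\Delta_\Gamma}$ is Gaussian convolution. Define $\mathcal E_\Gamma(W)=\log(e^{\Delta_\Gamma}e^W)$ by its cumulant series. Suppose that
$$R\int|\Gamma(p)|\frac{d^2p}{(2\pi)^2}<\gamma^2,\qquad \sup_Q\sum_{Q'}\max_{x\in Q,\,y\in Q'}R\,|\Gamma(x,y)|\Big(1+\frac{|x-y|}R\Big)^\beta\le\Xi .$$

**Lemma 1.** *The first assumption implies $\|e^{\pm\Delta_\Gamma}W\|_{k,\kappa,\beta}\le\|W\|_{k,\kappa+\gamma,\beta}$. Under both assumptions, the term of order $j$ in $\mathcal E_\Gamma(W)$ has $(k,\kappa,\beta)$-norm at most $8^j\,\Xi^{j-1}\|W\|^j_{k,\kappa+\gamma+1,\beta}$.*

*Proof.* The tree formula [BK, AR] expresses the joint cumulant of even monomials $X_1,\dots,X_j$ as
$$\sum_{\mathcal T}\int dP_{\mathcal T}(u)\;e^{\Delta_{u\otimes\Gamma}}\prod_{\{i,i'\}\in\mathcal T}\Delta_\Gamma^{ii'}\;X_1\cdots X_j.\tag{6}$$
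Each $X_i$ has its own copy of the field, and the copies are identified at the end. The sum is over trees on $\{1,\dots,j\}$. The operator $\Delta^{ii'}_\Gamma$ contracts a field of $X_i$ with one of $X_{i'}$, and $P_{\mathcal T}$ is a probability measure on positive semidefinite matrices with unit diagonal.

By Gram's inequality, the full contraction of $n'$ fields by $e^{\Delta_{u\otimes\Gamma}}$ is at most $(\gamma R^{-1/2})^{n'}$. Summing over the contracted subset therefore replaces $\kappa$ by $\kappa+\gamma$. This proves the first claim and the case $j=1$.

For $j\ge2$, a vertex of degree $d_i$ contributes
$$d_i!\binom{n_i}{d_i}(\kappa+\gamma)^{n_i-d_i}\le d_i!\,(\kappa+\gamma+1)^{n_i}.$$
The diameter weight is submultiplicative along the tree, and the source weights multiply. Root the tree at a monomial meeting $Q$, in at most $j$ ways, and sum from the leaves. Each line costs $\Xi$. There are at most $4^j$ degree sequences, each with $(j-2)!/\prod(d_i-1)!$ trees, and $\prod d_i\le2^j$. Dividing by $j!$ gives the bound. ∎

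### Change of scale

At scale $k$ only momenta in $\Omega_k=\{|p|<3/R_k\}$ matter. Identify two interactions if they agree after every substitution $\psi\mapsto\varphi*\psi$ with $\hat\varphi\in C_c^\infty(\Omega_k)$. **From now on, norms at scale $k$ are the quotient norms.**

Lemma 1 passes to the quotient when $\Gamma$ is compactly supported in $\Omega_k$: take $\hat\varphi=1$ on that support and on the external momenta. Any field may be replaced by $\varphi_k*\psi$, where $\hat\varphi_k(p)=\chi(R_kp/3)$. In particular $F_2$, like $F_1$ and $F_4$, has norm bounded uniformly in $k$.

A source-free term of degree 2 or 4 is equivalent to its average over shifts of all positions, because its total momentum is less than $\pi$. It therefore has a symbol, the Fourier transform of its kernel. So does the coefficient of $A_\pm(0)$ in the $A_\pm\psi\psi$ terms. Call $U$ *irrelevant* if

- it has no $\psi$-independent terms,
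- its $\psi\psi$ symbol is $O(|p|^2)$, and
- its $\psi^4$ and $A_\pm\psi\psi$ symbols vanish at zero momentum.

**Lemma 2.** *Let $\beta\in\{2,3\}$. If $\ell$ is large enough, independently of $\kappa$, then:*

*(a) $\|U\|_{k+1,\kappa,\beta}\le C\ell\,\|U\|_{k,\kappa/2,\beta}$ for all $U$;*

*(b) $\|U\|_{k+1,\kappa,\beta}\le\frac14\|U\|_{k,\kappa,\beta}$ if $U$ is irrelevant;*

*(c) $\|U\|_{k+1,\kappa,\beta}\le\frac\ell4\|U\|_{k,\kappa,\beta}$ if $U$ is source-free and its $\psi\psi$ symbol vanishes at $0$.*

*Proof.* Constants in this proof are independent of $\ell$ and $\kappa$. The function $g(r)=(1+r/R)/(1+r/(\ell R))$ is increasing and concave with $g(0)=1$, so $g(r+r')\le g(r)g(r')$. Put $s'=\min(s,3/2)$. Passing from $k$ to $k+1$ multiplies the weight of $X$ by
$$\ell^{-n/2}g(|X|)^{-\beta}\prod_jg(d(y_j))^{-s_j}\le\ell^{-n/2}g(d(x))^{-s'},$$
for any point $x$ of $X$. Now $1/g(r)\le\ell^{-1}+(1+r/R)^{-1}$. Summing over the $\ell^2$ blocks inside a large block gives the factor
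$$C\ell^{\,2-s'-n/2}.$$
This proves (a). For $n\ge2$ the exponent is at most $-1/2$, except for the types $\psi\psi$, $\psi^4$ and $A_\pm\psi\psi$, where it is $1$, $0$ and $0$.

For these three types the norm of a representative is comparable to
$$\kappa^nR^{2-s-n/2}\sum_{X\bmod2\mathbb Z^2}|U(X)|(1+|X|/R)^\beta,\tag{7}$$
since $w_k$ sums to order $R$ over any square of side $R$. Write $\varphi=\varphi_{k+1}$ and $R'=\ell R$.

If a $\psi\psi$ kernel $W$ has symbol $O(|p|^j)$ with $j\in\{1,2\}$, replace it by $\sum_xW(x)\varphi(\cdot-x)$. We may subtract from $\varphi(\cdot-x)$ its Taylor polynomial in $x$ of degree $j-1$. The remainder has weighted $\ell^1$ norm at most
$$C(|x|/R')^j(1+|x|/R')^{\beta-j}\le C\ell^{-j}(1+|x|/R)^\beta .$$
So the sum in (7) gains a factor $C\ell^{-j}$.

For an irrelevant term of either other type, move all fermions to one point $y$, namely the position of the first fermion or of the source. The resulting local term vanishes. The difference telescopes into terms containing a factor
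$$\psi(x)-\psi(y)=\sum_v(\varphi(x-v)-\varphi(y-v))\psi(v).$$
Their total diameter weight is at most $C\min(1,|X|/R')(1+|X|/R')^\beta\le C\ell^{-1}(1+|X|/R)^\beta$.

Thus (b) holds with factor $C\ell^{-1/2}$, and (c) with factor $C$. ∎

We fix $\ell$ large and then $\kappa$ large. Write $\|\cdot\|=\|\cdot\|_{k,\kappa,3}$, the scale being clear from context, and call $\|\cdot\|_{k,\kappa/2,2}$ the *weak norm*.

## 4. The flow

At scale $k$, an interaction $U$ stands for the weight $\exp(e^{-\Delta_{\mathsf C_k}}U)$, integrated with covariance $\mathsf C_k$. In other words, $U$ is Wick ordered.

Let $|z|\le\frac12$. Add $zF_2$ to the interaction and absorb $e^{-zF_2}$ into the Gaussian. The covariance becomes
$$\frac{\chi_k}{(1+z\chi_k)D_\omega}=\Gamma_{k,z}+\frac{\mathsf C_{k+1}}{1+z},$$
which defines $\Gamma_{k,z}$. Integrate out $\Gamma_{k,z}$ and apply the substitution $\Sigma_z:\psi\mapsto(1+z)^{-1/2}\psi$. The new interaction is
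$$\mathcal R_k(z,U)=e^{\Delta_{\mathsf C_{k+1}}}\,\Sigma_z\,\mathcal E_{\Gamma_{k,z}}\big(e^{-\Delta_{\mathsf C_k}}U+zF_2\big).$$

The functions $q\mapsto R^{-1}\Gamma_{k,z}(q/R)$ are supported in $|q|\le2$, with each derivative bounded uniformly in $k$ and $z$. So $\gamma$ and $\Xi$ are uniformly bounded for $\Gamma_{k,z}$. So is $\gamma$ for $\mathsf C_k$ and $\mathsf C_{k+1}$.

For large $\kappa$ the four operations together lower $\kappa$ by at most half, and Lemma 2(a) restores it. Hence $\mathcal R_k$ is analytic and bounded on a fixed ball, uniformly in $k$, both in $\|\cdot\|$ and in the weak norm. Since $\mathsf C_k=\Gamma_{k,0}+\mathsf C_{k+1}$,
$$\mathcal R_k(z,U)=U+zF_2+O\big((|z|+\|U\|)^2\big).\tag{8}$$
By Cauchy's estimate, the remainder has Lipschitz constant $O(\varepsilon)$ on the ball of radius $\varepsilon$.

Define
$$U_1+S_1=e^{\Delta_{\mathsf C_1}}\mathcal E_{\Gamma_0}(W_0),\qquad U_{k+1}+S_{k+1}=\mathcal R_k(z_k,U_k),\tag{9}$$
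where $\mathcal E_{\Gamma_0}(W_0)$ is rewritten using (4), and $S_k$ collects the $\psi$-independent terms. The series for $W_0$ is geometric, so by Lemma 1, $U_1+S_1$ is analytic with norm $O(|\lambda|+|t|)$. Let $V_k$ be the source-free part of $U_k$.

We claim that
$$U_k=-z_kF_2+u_kF_4+\zeta_kF_1+I_k,\qquad I_k\text{ irrelevant}.\tag{10}$$
This defines $z_k$, and the coefficients are $O(\|U_k\|)$ by (7). The claim follows from the symmetries, which each step preserves.

- **$\psi\psi$ terms.** Phase invariance and translation by $1+i$ leave only $\sum_\omega(\psi^+_\omega,v_\omega\psi^-_\omega)$. Rotation gives $v_\omega(ip)=i\omega v_\omega(p)$. So $v_\omega$ is a multiple of $D_\omega$ up to $O(|p|^2)$. Reflection makes the two multiples equal.
- **$\psi^4$ terms.** Four fields have only one local quartic monomial.
- **$A_\pm\psi\psi$ terms.** Let $B_k$ be the part of $U_k$ linear in the sources, evaluated at $A_+\equiv1$ with the other sources zero. It is invariant under the phase and under translation by $1+i$, and rotation multiplies it by $i$. Rotation multiplies $\sum J_\omega$ by $i\omega$. So the quadratic part of $B_k$ at zero momentum is a multiple $\zeta_k\sum J_+$. Reflection gives the same coefficient for $A_-$.

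We need the initial values
$$u_1=-8\lambda+O(\lambda^2),\qquad\zeta_1=t(-2+O(\lambda)).\tag{11}$$
Stacks of length two contribute $2\alpha\sum_x\psi_x\psi_{x+1}\psi_{x+i}\psi_{x+1+i}$. On constant slow fields, (4) turns each summand into $-4J_+J_-$. Similarly, $E_b$ becomes $e_bJ_++\bar e_bJ_-$ plus terms that change sign when $b$ is moved by $1+i$. Summing over the eight edges with a given $y_b$ gives $\zeta_1$.

## 5. A conserved quantity

Fix $\omega$ and drop it from the notation. For symbols $a,b,c$, consider the following operators in the fields $\psi^\pm=\psi^\pm_\omega$:

- $M_a$ is multiplication by $(\psi^+,a\psi^-)$.
- $N_b$ is the derivation $\psi^-\mapsto b\psi^-$, $\psi^+\mapsto b^{\mathsf T}\psi^+$.
- $\Delta_c$ contracts one pair with covariance $c$.
- $T$ is the derivation $\psi^\pm(x)\mapsto\pm\frac12\bar x\,\psi^\pm(x)$. It generates a shift of momentum.

Write $\dot a=\frac1{2i}(\partial_1-i\partial_2)a$, so that $\dot D_\omega=\frac12(\cos p_1+\omega\cos p_2)$. Up to constants,
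$$[M_a,T]=M_{\dot a},\quad[\Delta_c,T]=\Delta_{\dot c},\quad[\Delta_c,M_a]=N_{ac},\quad[\Delta_c,N_b]=\Delta_{2bc},\quad[N_b,M_a]=M_{2ab}.$$
Denote $T+M_a+N_b+\Delta_c$ by $(a,b,c)$, and put $\operatorname{Ric}(\Gamma)=\dot\Gamma+a\Gamma^2+2b\Gamma+c$. Conjugation $\mathcal D\mapsto O\mathcal DO^{-1}$ then sends $(a,b,c)$ to
$$\begin{aligned}
&(a+\dot q-2bq+cq^2,\ b-cq,\ c)&&\text{for }O=e^{M_q},\\
&(a,\ b+a\Gamma,\ \operatorname{Ric}(\Gamma))&&\text{for }O=e^{\Delta_\Gamma},\\
&(a/(1+z),\ b,\ (1+z)c)&&\text{for }O=\Sigma_z.
\end{aligned}\tag{12}$$

With $G_k=(1-\chi_k)/D$, define
$$\mathcal D_{k,\omega}=\big(\dot D,\ \hat\varphi_k\dot DG_k,\ \dot G_k+\dot DG_k^2\big).$$
The last symbol equals $-\dot\chi_k/D-\chi_k(1-\chi_k)\dot D/D^2$, so it is smooth and supported in $1\le R|p|\le2$. For neutral source-free $V$, put $W=e^{-\Delta_{\mathsf C_k}}V$ and
$$\Phi_{k,\omega}(V)=R^{-1}e^{\Delta_{\mathsf C_k}}\big(e^{-W}\mathcal D_{k,\omega}e^W\big).$$

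This is a polynomial of degree two in $V$. It is bounded from $\|\cdot\|$ to the weak norm, uniformly in $k$. Indeed, $T$ multiplies a neutral monomial by a number of size at most $n|X|$. The kernel of $R^{-1}b$ has bounded weighted $\ell^1$ norm, and $R^{-1}c$ obeys the same bounds as $\Gamma_{k,z}$. Lowering $\beta$ absorbs the factor $|X|/R$, and lowering $\kappa$ absorbs the powers of $n$.

**Lemma 3.** *For small $z$ and small neutral source-free $V$,*
$$\Phi_{k+1,\omega}(\mathcal R_k(z,V))=\ell^{-1}\,\partial_V\mathcal R_k(z,V)\,\Phi_{k,\omega}(V).$$

*Proof.* Apply the three rules (12), in order, to $\mathcal D_{k,\omega}$, with $q=zD$ and $\Gamma=\Gamma_{k,z}$. Call the result $(a',b',c')$.

On $\Omega_{k+1}$ we have $\chi_k=1$. There the initial triple is $(\dot D,0,0)$ and $\Gamma=G_{k+1}/(1+z)$. The rules give exactly the triple of $\mathcal D_{k+1,\omega}$.

Outside $\Omega_{k+1}$ the values of $a'$ and $b'$ do not affect the equivalence class, and we must show $c'=0$. There $\Gamma=\mathsf C_k/(1+q\mathsf C_k)$. Expanding gives
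$$c'=(1+z)(1+q\mathsf C_k)^{-2}\operatorname{Ric}(\mathsf C_k),$$
with Ric formed from the initial triple. This is trivially zero outside $\Omega_k$. On $\Omega_k$, since $\mathsf C_k+G_k=1/D$,
$$\operatorname{Ric}(\mathsf C_k)=\dot{\mathsf C}_k+\dot G_k+\dot D\,(\mathsf C_k+G_k)^2=0.$$

So $\Sigma_ze^{\Delta_\Gamma}e^{zF_2}$ intertwines $\mathcal D_{k,\omega}$ and $\mathcal D_{k+1,\omega}$. Applied to $e^W$, this is the claim when $W$ is a finite sum of neutral monomials. Both sides of the claim are absolutely convergent sums of multilinear expressions in the monomials of $W$, so it holds in general. ∎

Let $\phi_{k,\omega}(V)$ be the coefficient of $R^{-1}\sum J_+$ in the zero-momentum quadratic part of $\Phi_{k,\omega}(\bar V)$. Then $\phi_{k,+}(0)=1$ and $\phi_{k,-}(0)=0$. Hence
$$\tau_k=\phi_{k,-}/\phi_{k,+}$$
is analytic and uniformly bounded on a fixed ball.

We compute its derivative at $0$ in the direction $F_4$. We have $TF_4=0$, and the kernel of $\mathsf C_k$ vanishes on the diagonal. Only the contraction of $J_-$ with $c+2b\mathsf C_k$ remains:
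$$\partial\tau_k(0)F_4=\int\Big(\frac{\dot\chi_k}{D_-}-\chi_k(1-\chi_k)\frac{\dot D_-}{D_-^2}\Big)\frac{d^2p}{(2\pi)^2}=\frac1{4\pi}+O(R^{-2}).\tag{13}$$
Indeed $\dot D_-=O(|p|^2)$, and $\dot\chi_k/D_-=-\frac{\chi_k'(|p|)}{2|p|}(1+O(|p|^2))$. As $\ell$ is large, (13) is bounded away from zero for all $k$.

Apart from a radial cutoff, each term of $\mathcal D_{k,\omega}$ is an iterated commutator of $T$ with $M_D$ and $\Delta_{G_k}$. So $\mathcal D_{k,\omega}$ transforms like $T$: rotation multiplies it by $i$, and the exchange $\psi_-^+\leftrightarrow\psi_-^-$ multiplies it by $\omega$.

**Proposition 4.** *For small complex $\lambda,t$, the flow (9) is defined for all $k$, and $\|U_k\|\le C(|\lambda|+|t|)$. There are analytic functions $\tau(\lambda)=-2\lambda/\pi+O(\lambda^2)$ and $\rho(\lambda)=-2+O(\lambda)$ such that*
$$\tau_k(V_k)=\tau(\lambda)+O(2^{-k}),\qquad\zeta_k=t\rho(\lambda)\,\phi_{k,+}(V_k)+O(|t|2^{-k}).\tag{14}$$

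*Proof.* Suppose that $\varepsilon=\max_{j\le k}\|V_j\|$ is small. The following estimates are for scales up to $k$.

*Step 1: crude bounds.* By (8), (10) and Lemma 2(b),
$$\|V_j-u_jF_4\|\le C(|\lambda|+\varepsilon^2),\qquad\|V_j\|\le C(|\lambda|+j\varepsilon^2).\tag{15}$$
The difference $V_j-\bar V_j$ is irrelevant; call its norm $e_j$. The interaction $\mathcal R_j(z_j,\bar V_j)$ is neutral, and it differs from $V_{j+1}$ by $V_j-\bar V_j+O(\varepsilon e_j)$. Hence $e_{j+1}\le(\frac14+C\varepsilon)e_j$, so $e_j\le C|\lambda|3^{-j}$.

*Step 2: three solutions of one linear equation.* In this step $Y_j$ and $P_j$ are measured in the weak norm. Consider
$$Y^0_j=\Phi_{j,+}(\bar V_j),\qquad\Phi_{j,-}(\bar V_j),\qquad B_j/(tR_j).$$
Each of these sequences satisfies
$$Y_{j+1}=\ell^{-1}\partial_V\mathcal R_j(z_j,V_j)Y_j+O(e_j).$$
For the first two this is Lemma 3. For the third it is the linearization of (9), with no error and no condition on $t$. In each case the zero-momentum quadratic part is a multiple of $\sum J_+$, by the symmetry argument given for $B_j$.

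Let $Y_j$ be the second or third sequence. Choose $r_j$ so that $P_j=Y_j-r_jY^0_j$ has no zero-momentum quadratic part. Thus $r_j=\tau_j(V_j)$ or $r_j=\zeta_j/(t\phi_{j,+}(V_j))$. By (8),
$$P_{j+1}+(r_{j+1}-r_j)Y^0_{j+1}=\ell^{-1}P_j+O\big(\|V_j\|\,\|P_j\|+(1+|r_j|)e_j\big).$$
Taking the coefficient of $J_+$ bounds $|r_{j+1}-r_j|$ by the error term. Lemma 2(c) then gives $\|P_{j+1}\|\le\frac13\|P_j\|+C(1+|r_j|)e_j$. By induction, $|r_j|\le|r_1|+1$, $\|P_j\|\le C2^{-j}$, and
$$|r_{j+1}-r_j|\le C2^{-j}(\|V_j\|+|\lambda|).\tag{16}$$

*Step 3: closing the bound.* We have $\tau_1(V_1)=O(\lambda)$, so (15) and (16) give $|\tau_j(V_j)|\le C(|\lambda|+\varepsilon^2)$. On the other hand, (15) gives
$$\tau_j(V_j)=u_j\,\partial\tau_j(0)F_4+O(|\lambda|+\varepsilon^2).$$
By (13), $|u_j|\le C(|\lambda|+\varepsilon^2)$. Thus $\varepsilon\le C(|\lambda|+\varepsilon^2)$, which forces $\varepsilon\le2C|\lambda|$. For small $\lambda$, $V_{k+1}$ is then still small, and the induction continues for all $k$.

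Now (16) gives (14), and the limits are analytic by uniform convergence. By (8) and (11), $\partial_\lambda V_k|_{\lambda=0}=-8F_4+O(4^{-k})$, so $\tau'(0)=-2/\pi$. At $\lambda=0$ we have $\zeta_k=-2t$. Finally, $|\zeta_k|\le C|t|$ and $\|I_{k+1}\|\le\frac14\|I_k\|+C\|U_k\|^2$ give the bound on $U_k$. ∎

## 6. Duality

Let $\Theta$ be the substitution
$$\psi^+_-\leftrightarrow\psi^-_-,\qquad A_-\mapsto-A_-,\qquad A'\leftrightarrow A''.$$
It is an isometry, preserves irrelevance, and commutes with $\mathcal R_k(z,\cdot)$. It fixes $F_1$ and $F_2$ and changes the sign of $F_4$. The transformation rule for $\mathcal D_{k,\omega}$ gives $\phi_{k,\omega}(\Theta V)=\omega\,\phi_{k,\omega}(V)$.

Since $\tau'(0)\ne0$, we can define $\lambda^*$ and $t^*$ analytically by
$$\tau(\lambda^*)=-\tau(\lambda),\qquad t^*\rho(\lambda^*)=t\rho(\lambda).$$
Put $U_k^*=\Theta U_k(\lambda^*,t^*)$ and $S_k^*=\Theta S_k(\lambda^*,t^*)$. These satisfy the recursion in (9) and the decomposition (10). By the choice of $\lambda^*$ and $t^*$, they also satisfy (14), with the same constants $\tau(\lambda)$ and $t\rho(\lambda)$.

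**Proposition 5.** $\|S_k-S_k^*\|\le C2^{-k}$.

*Proof.* Let $\varepsilon=|\lambda|+|t|$ and
$$\delta_k=\|U_k-U_k^*\|,\qquad\delta_k'=|z_k-z_k^*|+\|I_k-I_k^*\|.$$
Subtracting the two copies of (14) and using (13) gives
$$|u_k-u_k^*|+|\zeta_k-\zeta_k^*|\le C(2^{-k}+\delta_k'+\varepsilon\delta_k).$$
Hence $\delta_k\le C(2^{-k}+\delta'_k)$. By (8) and Lemma 2(b),
$$\delta'_{k+1}\le\tfrac14\delta'_k+C\varepsilon\delta_k\le\tfrac13\delta'_k+C2^{-k}.$$
So $\delta_k\le C2^{-k}$, and the claim follows because $\mathcal R_k$ is Lipschitz. ∎

## 7. Removing the torus and the mass

The series $S_k$ depends on the sources only through $\mathsf A$, and as a series in $\mathsf A$ it has the lattice symmetries. In this section we may therefore take $A_\pm=0$ and fix a small $t\neq0$.

**Proposition 6.** *Each coefficient of $\sum_kS_k$ converges, uniformly for small complex $\lambda$. For small real $\lambda$, coefficient by coefficient in $\mathsf A$,*
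$$\lim_{m\downarrow0}\lim_{L\to\infty}\big\langle e^{\sum\mathsf A_b1_b}\big\rangle_{L,\lambda,m}=\exp\sum_kS_k .$$

*Proof.* Now $U_k-V_k$ is irrelevant, so (8) and Lemma 2(b) give
$$\|U_k-V_k\|+\|S_k\|\le C2^{-k}.\tag{17}$$
Since $w_k\ge1/(1+d)$, the first claim follows. Fix a small $\delta>0$, and let $\lambda$ be real with $|\lambda|\le\delta^2$.

*Step 1: the mass in the plane.* Run (9) from $W_0$ with $m>0$, keeping the massless values $z_k$. Call the results $U^m_k,V^m_k,S^m_k$. The phase, vertical translation and conjugation symmetries survive. They give
$$V_k^m-V_k=\mu_kR_k^{-1}F_M+P_k,\qquad F_M=\sum_{x,\omega}\psi^+_\omega(x)\psi^-_{-\omega}(x),$$
where $\mu_k$ is real and the $\psi\psi$ symbol of $P_k$ vanishes at $0$. By (4), $\mu_1=-\ell m(1+O(|\lambda|+m))$. Also $\|P_1\|\le Cm$.

As long as $|\mu_k|\le\delta$, (8) and Lemma 2(c) give inductively
$$|\mu_{k+1}-\ell\mu_k|\le C\delta|\mu_k|,\qquad\|P_{k+1}\|\le\tfrac\ell4\|P_k\|+C\delta|\mu_k|,$$
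and hence $\|P_k\|\le C(3^{-k}+\delta)|\mu_k|$. Let $N$ be the first scale with $|\mu_N|>\delta$. Then $N\to\infty$ as $m\to0$, and for small $m$,
$$\|V_N^m-\mu_NR_N^{-1}F_M\|\le C\delta^2.$$
The proof of (17) applies to the massive flow for $k\le N$.

At scale $N$, absorb $\mu_NR^{-1}F_M$ into the Gaussian. The covariance becomes
$$\chi_N\begin{pmatrix}D_+&-\chi_N\mu_N/R\\-\chi_N\mu_N/R&D_-\end{pmatrix}^{-1}.$$
The matrix being inverted has determinant $-(\sin^2p_1+\sin^2p_2+\chi_N^2\mu_N^2/R^2)$. In the variable $q=Rp$, the covariance is therefore $R$ times a function supported in $|q|\le2$, whose derivatives of order $j$ are $O((|q|+\delta)^{-1-j})$.

So its $\gamma$ is bounded independently of $\delta$, and we include it in the choice of $\kappa$. A dyadic piece $|q|+\delta\asymp r$ has kernel at most $CR^{-1}r(1+r|x|/R)^{-3}$. Summing these gives $\Xi\le C/\delta$ for $\beta=0$.

Since $\Xi\delta^2$ is small, Lemma 1 integrates out the whole remaining field. This gives a last term $S^m_{N+1}$, of norm $O_\delta(2^{-N})$ with $\beta=0$. For fixed $k$, $S_k^m\to S_k$ as $m\to0$. Together with (17), this yields $\sum_{k\le N+1}S^m_k\to\sum_kS_k$ coefficientwise.

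*Step 2: the torus.* Fix $m$, and with it $N$ and $\mu_N$. Work modulo source monomials above a fixed degree. The source weights are then bounded above and below, so our norms are equivalent to ones without them.

A phase-invariant interaction defines one on the torus, by summing its monomials modulo $L\mathbb Z^2$. Equivalent interactions have the same torus integral, because periodization commutes with Fourier multipliers. Allow any twist $\theta\in\mathbb R^2\setminus2\pi\mathbb Z^2$, so that there is no zero mode. The torus covariances $\Gamma^{L,\theta}$ are the twisted periodizations of the plane ones.

In (6) on the torus, lift the tree to the plane. The result is the periodization of the plane formula, with $\Gamma$ on the tree lines and $\Gamma^{L,\theta}$ in the exponential. For large $L$ this modified series obeys Lemma 1, since the integral defining $\gamma$ is replaced by a Riemann sum. As $L\to\infty$, $\Gamma^{L,\theta}\to\Gamma$ pointwise, uniformly in $\theta$. By dominated convergence, the modified series tends to $\mathcal E_\Gamma(W)$ in norm. The ring correction to $W_0$ also tends to $0$ in norm.

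Perform the same $N+1$ integrations on the torus, with the same $z_k$ and $\mu_N$. The maps involved are analytic and uniformly bounded, hence equicontinuous. So for large $L$,
$$Z^\theta(\mathsf A)=Z^\theta(0)\exp S^{L,\theta}(\mathsf A),\qquad S^{L,\theta}\to\sum_{k\le N+1}S_k^m,$$
coefficientwise and uniformly in $\theta$. All $N+1$ covariances have smooth symbols, so both sides are continuous in $\theta$, and the formula extends to $\theta=0$.

Insert this in (3). The four weights $c_\theta Z^\theta(0)/(2Z)$ are bounded and sum to $1$, and the four exponentials have the same limit. Step 1 finishes the proof. ∎

In particular, $\langle\cdot\rangle_\lambda$ exists and is translation invariant.

## 8. Proof of the theorem

### Two dual observables

Let $r=|\xi-\eta|$ and
$$f(z)=\frac1{2\pi}\log\frac{z-\xi}{z-\eta},\qquad\tilde\chi(z)=\chi\Big(\frac{z-\xi}{4r^2}\Big).$$
We cut $f$ along a shortest dual path from $\xi$ to $\eta$ and take $f(\infty)=0$. Integrating from $b^+$ to $b^-$ and omitting the jump at the cut, put
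$$\mathsf a_b=\int_bd(\tilde\chi\operatorname{Im}f),\qquad\mathsf a_b^*=i\int_bd(\tilde\chi\operatorname{Re}f).$$

For finitely supported $g$, the sum $\sum_b(g(b^-)-g(b^+))1_b$ does not depend on the matching. Now $\operatorname{Im}f$ jumps by $1$ across the cut, while $\operatorname{Re}f$ does not jump. Hence
$$\sum_b\mathsf a_b1_b=\pm H+\text{const},\qquad\sum_b\mathsf a^*_b1_b=\text{const}.\tag{18}$$

Put $a_-=\tilde\chi f'/(2i)$ and $a_+=\overline{a_-}$. Define $a',a''$ by
$$\mathsf a_b=\bar e_ba_+(y_b)+e_ba_-(y_b)+a'_b,\qquad\mathsf a^*_b=\bar e_ba_+(y_b)-e_ba_-(y_b)+a''_b.$$
The main terms are $\tilde\chi\operatorname{Im}(e_bf')$ and $i\tilde\chi\operatorname{Re}(e_bf')$. Also $|f\nabla\tilde\chi|\le Cr^{-3}$, and this term lives where $d\asymp r^2$. So on the edges of the lattice,
$$|a_\pm|\le\frac C{1+d},\qquad|\nabla a_\pm|\le\frac C{(1+d)^2},\qquad|a'|+|a''|\le\frac C{(1+d)^{3/2}}.\tag{19}$$

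Fix a small $t\neq0$ and substitute $(A_\pm,A',A'')=t'(a_\pm,a',a'')$. By (5), $S_k$ is evaluated at $\mathsf A=t't\,\mathsf a$, and $S_k^*$ at $\mathsf A=t't^*\mathsf a^*$.

By Proposition 6 and (18), the terms of degree at least two in $\sum_kS_k^*$ vanish. This holds for real $\lambda^*$, and then for complex $\lambda^*$ by analyticity. Since $H$ is centred, as power series in $t'$,
$$\log\langle e^{\pm t'tH}\rangle_\lambda=\sum_k(S_k-S_k^*)_{\text{degree}\ge2}.\tag{20}$$
Every monomial here either has the form $A_\omega A_{\omega'}$ or has dimension $s\ge5/2$.

### Terms of dimension at least 5/2

Let $X$ be such a monomial, with $q$ sources, and let $x$ be any of its points. By (19), its value is at most
$$|Ct'|^q\prod_jw_k(y_j)^{s_j}\,(1+|X|/R)^{5/2}\,(1+d(x)/R)^{-5/2}.$$
The last factor is summable over blocks, uniformly in $k,\xi,\eta$. By Proposition 5, for $|t'|\le1/C$ these terms converge absolutely and contribute at most $\sum_kC2^{-k}\le C$.

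### The quadratic term

Write the remaining part of (20) as
$$\sum_{\omega,\omega'}\sum_{y,v\in2\mathbb Z^2}\Pi_{\omega\omega'}(v)A_\omega(y)A_{\omega'}(y+v),\qquad\Pi=\sum_k\Pi_k.$$
Since $w_k\ge1/R_k$, Proposition 5 gives $\sum_v|\Pi_k(v)|(1+|v|/R_k)\le C2^{-k}$. Therefore
$$\sum_v|\Pi(v)|\log(2+|v|)\le C\sum_kk2^{-k}\le C.\tag{21}$$

Rotation multiplies the constant sources $A_\pm$ by $\pm i$, so $\sum_v\Pi_{\omega\omega}(v)=0$. Define $K$ by
$$\sum_v\big(\Pi_{+-}(v)+\Pi_{-+}(v)\big)=\frac8\pi K(\lambda)t^2 .$$
It is analytic in $\lambda$ by uniform convergence, and it does not depend on $t,\xi,\eta$.

By (19),
$$\sum_y|a_\omega(y)|\,|a_{\omega'}(y+v)-a_{\omega'}(y)|\le C\log(2+|v|).$$
To see this, use Cauchy–Schwarz where $d(y)\le2|v|+2$ and the gradient bound elsewhere. By (21), we may replace $a_{\omega'}(y+v)$ by $a_{\omega'}(y)$ at a bounded cost.

Finally, $|f'|=1/(2\pi d)+O(1/r)$ for $d\le r/2$, and $|f'|\le Cr/d^2$ otherwise. Hence
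$$\sum_{y\in2\mathbb Z^2}a_+(y)a_-(y)=\frac1{16\pi}\log r+O(1).$$

So the series (20) converges for $|t'|\le1/C$ and equals $\frac{K(\lambda)(t't)^2}{2\pi^2}\log r+O(1)$. This proves (1) and (2), and (2) shows that $K$ is real for real $\lambda$.

At $\lambda=0$, dominated convergence in the Fourier integral for the covariance identifies $\langle\cdot\rangle_0$ with the uniform domino measure. Its height variance is $\pi^{-2}\log r+o(\log r)$ [KOS]. Thus $K(0)=1$. ∎

## 9. The Gaussian free field

The same argument gives the scaling limit in [GMT17, Theorem 3].

**Corollary.** *Fix the height to be $0$ at one face. For $\phi\in C_c^\infty(\mathbb R^2)$ with $\int\phi=0$, the variable $\varepsilon^2\sum_\eta\phi(\varepsilon\eta)h_\eta$ converges in law, as $\varepsilon\to0$, to a centred Gaussian of variance*
$$-\frac{K(\lambda)}{2\pi^2}\iint\phi(x)\phi(y)\log|x-y|\,dx\,dy .$$

*Proof.* Let $\Psi=\frac1{2\pi}\log|\cdot|*\phi$, whose derivatives of order $j$ are $O((1+|z|)^{-1-j})$. Put $g(z)=\Psi(\varepsilon z)\chi(\varepsilon^2z)$. The discrete Laplacian of $g$ differs from $\varepsilon^2\phi(\varepsilon\,\cdot)$ by a function of $\ell^1$ norm $O(\varepsilon)$, supported within distance $O(\varepsilon^{-2})$ of the origin. By (2), this difference contributes $o(1)$ in $L^2$.

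After summation by parts, it remains to consider the centred sum $\sum_b\mathsf a_b(1_b-\langle1_b\rangle)$, where $\mathsf a_b$ is the value of $g$ on the face to the right of $b$ minus its value on the left. Take $\mathsf a^*_b=i(g(b^-)-g(b^+))$, $a_-=-i\partial_zg$ and $a_+=\overline{a_-}$. Then (19) holds uniformly in $\varepsilon$, with $\xi=\eta$ the base face, and so does the analogue of (20).

All sources tend to $0$ pointwise. By dominated convergence, the terms of dimension at least $5/2$ vanish in the limit, and the quadratic term tends to $\frac{K(\lambda)(t't)^2}{2\pi}\int|\nabla\Psi|^2$. The moment generating functions thus converge near the origin to that of the stated Gaussian. ∎
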